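# Weighted Column-Sparse Packing: The Exact Integrality Gap and an Approximation Beyond It

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weighted packing integer programs in which each item consumes arbitrary amounts of at most $k$ resources. We prove that the natural linear programming relaxation has integrality gap exactly $2k-1$ for every $k\ge2$, and give a deterministic polynomial-time algorithm attaining this ratio. This settles a question of Parekh (2011). The best previous guarantee for general $k$ was $2k+o(k)$, relative to a strengthened relaxation. We then go below the gap. For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm approximates the integer optimum within $(1+\varepsilon)(k+3/2)$. The same method improves the ratio for maximum-weight independent set in $t$-interval graphs from $2t$ to $(1+\varepsilon)(t+1)$. The analysis covers a blocking event, state by state, by quantities that a fractional solution controls.

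## 1 Introduction

A computing platform may manage thousands of budgets while each job draws on only a few. Bandwidth reservation and auctions for small bundles have the same feature. In such systems, the quality of an allocation should depend on how many resources a single request uses.

The standard model is the *$k$-column-sparse packing integer program* ($k$-CS-PIP). Each item has a weight and consumes at most $k$ resources. We seek a set of maximum weight that respects every capacity. Knapsack, $k$-set packing and hypergraph demand matching are special cases.

The first challenge is asymmetry. An item that fills a resource is blocked by any other user of that resource, however small. The same item may be a negligible user elsewhere, so no single ordering by size works for all resources.

The second challenge is that one item can displace arbitrarily many items of an optimal solution. Local-search analyses for set packing rely on a bound for this number.

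Existing results handle the first challenge with a loss. Bansal et al. (2012) proved that the natural relaxation has gap between $2k-1$ and $8k$. After adding constraints on heavy items, they obtained the ratio $ek+o(k)$, which Brubach et al. (2018) improved to $2k+O(k^{0.8}\operatorname{polylog}k)$. Parekh (2011) determined the gap for $k=2$, and proved the bound $2k$ when all resources order the items consistently. He left the extension to general $k$-CS-PIP open.

We therefore ask *how much the linear relaxation loses exactly, and whether an efficient algorithm must lose as much when weights are arbitrary.*

### 1.1 Our Contributions

**The exact integrality gap.** We round the natural relaxation within a factor $2k-1$ for every $k\ge2$ (Theorem 1). This matches the example of Bansal et al. and determines the gaps of both the natural and the strengthened relaxation.

**An approximation beyond the gap.** We give a $(1+\varepsilon)(k+3/2)$-approximation for arbitrary weights (Theorem 2). This halves the leading constant of the previous guarantee. For small $\varepsilon$ it is below the integrality gap for every $k\ge3$.

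**Multiple-interval graphs.** The second algorithm uses only two structural properties. Both hold for independent sets in $t$-interval graphs, where we obtain the ratio $(1+\varepsilon)(t+1)$ (Theorem 3).

Table 1 collects the bounds. We do not determine the best constant achievable relative to the integer optimum $\mathrm{OPT}$.

*Table 1: Approximation ratios. $Z_{\rm LP}$ and $Z_{\rm H}$ are the natural and strengthened LP values.*

| Problem | Benchmark | Previous ratio | This paper | Known lower bound |
|---|---|---|---|---|
| $k$-CS-PIP, $k\ge3$ | $Z_{\rm LP}$ | $8k$; $4k+o(k)$ | $2k-1$ | $2k-1$ |
| $k$-CS-PIP, $k\ge3$ | $Z_{\rm H}$ | $2k+o(k)$ | $2k-1$ | $2k-1$ |
| $k$-CS-PIP, $k\ge3$ | $\mathrm{OPT}$ | $2k+o(k)$ | $(1+\varepsilon)(k+3/2)$ | $\Omega(k)$ |
| $t$-interval graphs, $t\ge2$ | $\mathrm{OPT}$ | $2t$ | $(1+\varepsilon)(t+1)$ | $\Omega(t)$ |

The entry $4k+o(k)$ follows from Brubach et al. because $Z_{\rm H}\ge Z_{\rm LP}/2$. The last two lower bounds are inherited from set packing and assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$ (Lee et al., 2025).

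### 1.2 Related Work

**Multidimensional online allocation.** A related online problem is studied by Wang, Li and Yan (2023), who build on Jiang et al. (2024). They maintain a distribution of feasible states whose marginals are calibrated to an LP solution. They then cover the indicator of a nonempty state by a combination of load and heavy-assignment count.

Our accounting is similar but concerns offline packing, where different items use different resources. A blocking bound for every item is not available here, so we prove bounds on average. Heavy items enter through a graded correction in Section 3, and calibrated marginals drive the local search in Section 4.

**Sparse packing and demand matching.** Early bounds for $k$-CS-PIP appear in Pritchard and Chakrabarty (2011). For the special case of $k$-hypergraph demand matching, Pan and Goemans (2026) list $2k$ as the best LP-relative ratio. Theorem 1 improves this as well. Goemans and Pan (2026) beat the ratio $3$ for demand matching in graphs, a case we do not improve. Better ratios are also known for set packing; see Berman (2000) and arXiv:2612.07662.

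**Local ratio and iterative packing.** Bar-Yehuda et al. (2006) introduced the fractional local ratio method, together with averaging against the LP solution, to obtain the ratio $2t$ for $t$-interval graphs. Chan and Lau (2012) combined it with a count of tight constraints. Our first algorithm follows this scheme. Its single-item bound, and its treatment of integral coordinates and of $k=2$, come from Parekh (2011). The new ingredients are Lemmas 3 and 4.

**Local search.** Our second algorithm uses claw-shaped exchanges and powers of weights, as Berman (2000) does, within the round-or-cut framework of Carr et al. (2000). The factor of two it saves resembles the saving in the fractional version of Reed's colouring bound (Molloy and Reed, 2002). That bound and Berman's analysis limit the neighbourhood of each vertex. We need only an average bound, because we optimize many solutions together.

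### 1.3 Notations

We write $[n]=\{1,\dots,n\}$ and $a^+=\max\{a,0\}$. For a vector $y$ and a set $U$, let $y(U)=\sum_{i\in U}y_i$. Double sums run over ordered pairs and include the diagonal.

## 2 Model and Pairwise Reduction

### 2.1 Model

Item $i\in[n]$ has a rational weight $w_i>0$ and a rational size $s_{ir}\in[0,1]$ in each resource $r$. Capacities are scaled to one, and items that do not fit alone have been deleted. Let $N_r=\{i:s_{ir}>0\}$. Each item lies in at most $k$ of these sets. Item $i$ is *heavy* in $r$ if $s_{ir}>1/2$.

A set $S$ is *feasible* if $\sum_{i\in S}s_{ir}\le1$ for all $r$. Let $\mathcal F$ be the family of feasible sets and $\mathrm{OPT}=\max_{S\in\mathcal F}w(S)$. The fractional solutions form the polytope
$$\mathcal P=\Big\{x\in[0,1]^n:\ \sum_i s_{ir}x_i\le1\text{ for all }r\Big\}.$$

### 2.2 Pairwise Reduction

View a resource as a circle of circumference one, and its users as arcs. Two arcs of lengths $s$ and $t$ in uniformly random relative position meet with probability at most $s+t$. This suggests the symmetric coefficients
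$$c_{ii}=1,\qquad c_{ij}=\sum_{r:\,i,j\in N_r}(s_{ir}+s_{jr})\quad(i\ne j).\tag{1}$$
When summed over $j$, the terms $s_{jr}$ measure load, while the terms $s_{ir}$ count users. The count may be large for one item, but it is small on average.

**Lemma 1 (Pairwise reduction).** *For every $x\in\mathcal P$ and $U\subseteq[n]$,*
$$\sum_{i,j\in U}c_{ij}x_ix_j\le(2k+1)\,x(U).$$

*Proof.* The diagonal contributes at most $x(U)$. Resource $r$ contributes at most $2x(U\cap N_r)\sum_j s_{jr}x_j\le2x(U\cap N_r)$. Each item lies in at most $k$ resources. ∎

## 3 LP Relaxation and the Charge-and-Pack Algorithm

### 3.1 LP Relaxation

Let $Z_{\rm LP}=\max_{x\in\mathcal P}w\cdot x$. The strengthened value $Z_{\rm H}$ is obtained by adding the valid constraints $\sum_{i:\,s_{ir}>1/2}x_i\le1$. Thus $\mathrm{OPT}\le Z_{\rm H}\le Z_{\rm LP}$.

We recall the example of Bansal et al. (2012). Index items and resources by the integers modulo $2k-1$. Item $i$ has size $1$ in resource $i$ and size $\delta>0$ in resources $i+1,\dots,i+k-1$. No two items fit together, so $\mathrm{OPT}=1$ for unit weights. The vector with all entries $1/(1+(k-1)\delta)$ is feasible for both relaxations. Letting $\delta\to0$ shows that both gaps are at least $2k-1$.

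### 3.2 The Charge-and-Pack Algorithm

The exact constant requires sharper coefficients than (1). For $s,t\in(0,1]$, put
$$\phi_t(s)=\min\Big\{1,\frac{s}{1-t}\Big\},$$
with $\phi_1(s)=1$. The *charge vector* $a^i$ of item $i$ is
$$a^i_i=1,\qquad a^i_j=\sum_{r:\,i,j\in N_r}\phi_{s_{ir}}(s_{jr})\quad(j\ne i).$$

**Algorithm 1 (Charge-and-Pack).**

1. Start with the given weights $w$ and an empty stack.
2. While some weight is positive:
   - find a vertex $x$ of $\mathcal P$ that maximizes $w\cdot x$ and vanishes on items of nonpositive weight;
   - choose $i$ with $x_i>0$ and $a^i\cdot x\le2k-1$;
   - push $i$ onto the stack and replace $w$ by $w-w_ia^i$.
3. Start with $S=\emptyset$. Pop the items, adding each to $S$ if it fits. Return $S$.

### 3.3 Approximation Ratio and Analysis

**Theorem 1 (Exact integrality gap).** *For every $k\ge2$, Algorithm 1 runs in polynomial time and returns a feasible set of weight at least $Z_{\rm LP}/(2k-1)$. Hence the natural and strengthened relaxations both have integrality gap exactly $2k-1$.*

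**Analysis plan.** Lemma 2 shows that $a^i$ covers every state that contains or blocks $i$. It then suffices to show that the choice in Step 2 is always possible. Lemma 3 bounds the total charge within a resource. Lemma 4 balances the resulting savings across the resources of one item. Proposition 1 combines them with a count of tight constraints. The complete proofs are in Appendix A.

**Lemma 2 (Blocking cover).** *Let $S\in\mathcal F$. If $i\in S$ or $S\cup\{i\}\notin\mathcal F$, then $a^i(S)\ge1$.*

Define the *heavy excess* $\eta(s)=(2s-1)^+$. Also let $q(s)=\phi_s(s)$, with $q(0)=0$.

**Lemma 3 (Resource inequality).** *If $s_i\in(0,1]$, $x_i\ge0$ and $\sum_i s_ix_i\le1$, then*
$$\sum_{i,j}x_ix_j\,\phi_{s_i}(s_j)\le\sum_i x_i\big(2-\eta(s_i)\big).$$

*Proof idea.* Multiply the right side by the load $\sum_i s_ix_i$. The difference of the two sides is then a quadratic form, and it dominates a square term by term.

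**Lemma 4 (Item inequality).** *Let $k\ge3$, $A=2/(k-1)$, $0<x<1$ and $s_1,\dots,s_k\in[0,1]$. Define*
$$B=x+\sum_{r=1}^k\frac{1-xs_r}{1-s_r},\qquad F=\sum_{r=1}^k\big(\eta(s_r)+xq(s_r)-As_r\big)-1-x+\frac Ax,$$
*where $B=\infty$ if some $s_r=1$. If $B>2k-1$, then $F\ge0$.*

*Proof idea.* For small $x$, the term $A/x$ dominates. For larger $x$, the hypothesis forces enough heavy excess.

**Proposition 1 (An item of small charge).** *For $k\ge2$, every nonzero vertex $x$ of $\mathcal P$ has an item $i$ with $x_i>0$ and $a^i\cdot x\le2k-1$.*

*Proof idea.* Suppose that no item qualifies, and average the charges with weights $x_i$. The terms containing $A$ add up to a comparison between the total load and the size of the support. At a vertex with no coordinate equal to one, this comparison has the favourable sign.

## 4 Approximation Beyond the Integrality Gap

**Theorem 2 (Weighted sparse packing).** *For every fixed $\varepsilon>0$, weighted $k$-CS-PIP has a deterministic polynomial-time $(1+\varepsilon)(k+3/2)$-approximation. The degree of the polynomial does not depend on $k$.*

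In a *$t$-interval graph*, each vertex is a union of at most $t$ closed intervals on a line. Two vertices are adjacent if they intersect.

**Theorem 3 (Multiple-interval graphs).** *For every fixed $\varepsilon>0$, maximum-weight independent set in a $t$-interval graph with a given representation has a deterministic polynomial-time $(1+\varepsilon)(t+1)$-approximation.*

The complete proofs for this section are in Appendix B.

### 4.1 Exchange Systems

Let $\mathcal F$ now be any down-closed family on $[n]$ that contains all singletons and has a polynomial-time membership test. Let $\mathcal P\subseteq[0,1]^n$ be an explicitly given polytope containing its incidence vectors. Let $c$ be a given symmetric nonnegative rational matrix. We call these data a *$\Delta$-exchange system* if the following conditions hold.

**(Sparsity)** For all $x\in\mathcal P$ and $U\subseteq[n]$, we have $\sum_{i,j\in U}c_{ij}x_ix_j\le\Delta\,x(U)$.

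**(Exchange)** A procedure $\mathrm{Swap}(S,Q,J,\lambda)$ takes $S,Q\in\mathcal F$, a subset $J\subseteq S$ and positive integer prices $\lambda$. It returns a feasible $S'\subseteq S\cup Q$ in time polynomial in the input size and $\max_i\lambda_i$.

Moreover, for all $S,O\in\mathcal F$ there is a random nonnegative integer matrix $(Y_{ij})_{i\in O,j\in S}$ with $\mathbb E Y_{ij}\le c_{ij}$. For every outcome and all $Q\subseteq O$, $J$ and $\lambda$, it satisfies
$$\lambda(S')-\lambda(S)\ \ge\ \sum_{i\in Q}\Big(\lambda_i-\sum_{j\in S\setminus J}Y_{ij}\lambda_j\Big)-\lambda(J).\tag{2}$$

The matrix $Y$ is used only in the analysis.

**Lemma 5 (Two exchange systems).** *Every $k$-CS-PIP, with the matrix (1), is a $(2k+1)$-exchange system. The independent sets of a represented $t$-interval graph form a $2t$-exchange system.*

*Proof idea.* For packing, lay out $S$ and $O$ on each circle and rotate one layout at random. The entry $Y_{ij}$ counts overlaps.

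### 4.2 The Calibrated Exchange Algorithm

The algorithm tries to cover a given $x\in\mathcal P$ by many feasible sets. Each item has a quota proportional to $x_i$, and its price falls as the quota fills.

Fix an integer $p\ge5$ and set
$$\varepsilon=\frac1p,\qquad H=np,\qquad L_0=(np^2)^p,\qquad L=np^2L_0,$$
$$\rho=\frac{(1+\varepsilon)(1+\Delta/2)}{1-2\varepsilon},\qquad M=\lceil\rho LH\rceil,\qquad b_i=\lfloor Hx_i\rfloor.$$

The state is a list $S_1,\dots,S_M$ of feasible sets. Let $m_i$ be the number of sets containing $i$. The *level* and *price* of $i$ are
$$\psi_i=L-\lfloor m_i/b_i\rfloor,\qquad\lambda_i=\psi_i^{\,p},$$
where we put $\psi_i=L_0$ if $b_i=0$. Item $i$ is *active* if $\psi_i>L_0$. The potential is
$$G=\sum_{i:\,b_i>0}\ \sum_{h=0}^{m_i-1}\big(L-\lfloor h/b_i\rfloor\big)^p.$$

**Algorithm 2 (Calibrated Exchange).**

1. Start with all $S_\ell$ empty.
2. Compute $\mathrm{Swap}(S_\ell,Q,J,\lambda)$ for every $\ell$, every feasible set $Q$ of at most $p+1$ active items, and every $J\subseteq S_\ell$ with $|J|\le1$.
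3. If replacing some $S_\ell$ by one of its results increases $G$, do so, update the prices and return to Step 2. Otherwise stop.

### 4.3 Approximation Ratio and Analysis

Levels, prices and activity below refer to the final state. Each final set yields a linear inequality that all integer solutions satisfy.

**Lemma 6 (Valid inequalities).** *Let $S$ be one of the final sets. Every $z$ in the convex hull of the incidence vectors of $\mathcal F$ satisfies*
$$\sum_{i\text{ active}}z_i\psi_i\Big(1-\varepsilon-\sum_{j\in S}c_{ij}\frac{\lambda_j}{\lambda_i+\lambda_j}\Big)\le(1+\varepsilon)\,\psi(S).\tag{3}$$

*Proof idea.* Assign each item of a competing solution to its most expensive blocker in $S$. Local optimality limits the total gain assigned to any one blocker.

**Lemma 7 (Rounding).** *If $z=x$ satisfies (3) for all $M$ final sets, then*
$$\sum_{\ell=1}^M w(S_\ell)\ge LH\big(w\cdot x-2\varepsilon\max_iw_i\big).$$

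*Proof idea.* Average (3) over the sets. Calibration turns the result into a quadratic expression in $x$. The fractions $\lambda_j/(\lambda_i+\lambda_j)$ and $\lambda_i/(\lambda_i+\lambda_j)$ sum to one, so each conflicting pair is charged about once. This saves the factor of two.

**Proposition 2 (Round or cut).** *For every fixed $\varepsilon'>0$, a maximum-weight feasible set of a $\Delta$-exchange system can be approximated within $(1+\varepsilon')(1+\Delta/2)$, deterministically and in time polynomial in the input size and $\Delta$.*

Theorems 2 and 3 follow from Lemma 5 and Proposition 2, with $\Delta=2k+1$ and $\Delta=2t$.

## 5 Conclusion

The natural relaxation of $k$-column-sparse packing loses exactly $2k-1$ in the worst case, and heavy-item count constraints do not change this value. Inequalities generated by local search reduce the loss to about $k$ for arbitrary weights. The optimal leading constant for polynomial-time algorithms remains open. So does the exact gap for hypergraph demand matching when $k\ge3$.

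## Appendix A: Proofs for Charge-and-Pack

### A.1 Proof of Lemma 2

If $i\in S$, use $a^i_i=1$. Otherwise some resource $r$ of $i$ overflows. With $t=s_{ir}$, the items of $S\cap N_r$ have total size greater than $1-t\ge0$. Either one of them has $\phi_t(s_{jr})=1$, or their charges sum to their total size divided by $1-t$, which exceeds one. ∎

### A.2 Proof of Lemma 3

Put $h=2-\eta$ and
$$K(s,t)=t\,h(s)+s\,h(t)-\phi_t(s)-\phi_s(t).$$
For $0\le a\le1/2$, define $g(a)=-\sqrt{2a(1-2a)}$ and $g(1-a)=\sqrt{2a(1-2a)}$. We claim that $K(s,t)\ge g(s)g(t)$.

When $s+t\le1$,
$$s+t-\phi_t(s)=\frac{t(1-s-t)}{1-t}\ge t(1-s-t).\tag{4}$$
In particular, $\phi_t(s)\le\min\{1,s+t\}$ for all $s,t$. By symmetry there are three cases.

*Both sizes are at most $1/2$.* By (4) and the arithmetic–geometric mean inequality,
$$K(s,t)\ge(s+t)(1-s-t)\ge2\sqrt{st}\,\sqrt{(1-2s)(1-2t)}=g(s)g(t).$$

*Both sizes exceed $1/2$.* Write $s=1-a$ and $t=1-b$. Then
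$$K(s,t)=(1-b)(1+2a)+(1-a)(1+2b)-2=a(1-2b)+b(1-2a)\ge g(s)g(t).$$

*The sizes satisfy $s=1-a>1/2\ge t$.* Bounding both charges by $\min\{1,s+t\}$ gives
$$K(s,t)\ge t(1+2a)-2\min\{a,t\}.$$
The right side equals $-t(1-2a)$ if $t\le a$, and is at least $-a(1-2t)$ if $t\ge a$. In both cases it is at least
$$-\sqrt{at(1-2a)(1-2t)}\ge g(s)g(t).$$

This proves the claim. Hence $\sum_{i,j}x_ix_jK(s_i,s_j)\ge\big(\sum_ix_ig(s_i)\big)^2\ge0$. Expanding $K$ yields
$$\sum_{i,j}x_ix_j\phi_{s_i}(s_j)\le\Big(\sum_is_ix_i\Big)\Big(\sum_ix_ih(s_i)\Big)\le\sum_ix_ih(s_i).\qquad∎$$

### A.3 Proof of Lemma 4

Write $x=Au^2$ with $u>0$, and let $f(s)=\eta(s)+xq(s)-As$. Note that $A\le1$ and $kA\le3$.

For $s\le1/2$,
$$f(s)=\frac{x}{1-s}+A(1-s)-x-A\ge-A(1-u)^2.$$
If $u\ge1$, we also have $f(s)\ge(x-A)s\ge0$ on this range. For $s\ge1/2$,
$$f(s)=(1-A/2)\,\eta(s)+f(1/2),\qquad f(1/2)=x-A/2.\tag{5}$$
Consequently, for all $s\in[0,1]$,
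$$f(s)\ge(1-A/2)\,\eta(s)-A\big((1-u)^+\big)^2.\tag{6}$$

*Case 1: $u^2\le1/2$.* Here $x\le1/2$, so (6) gives $F\ge u^{-2}-\frac32-3(1-u)^2$. Since $u(1-u)\le1/4$,
$$u^2F\ge1-\tfrac34-\tfrac3{16}>0.$$

*Case 2: $u^2>1/2$.* Equivalently, $(k-1)x>1$. Let $\Pi=\sum_r\eta(s_r)$. We first show that
$$\Pi>0\qquad\text{and}\qquad1-\Pi\le\frac{2(1-x)}{1+(k-3)x}.\tag{7}$$
This is immediate if $\Pi\ge1$. If $\Pi<1$, then
$$\frac{1-xs_r}{1-s_r}=x+\frac{1-x}{1-s_r},\qquad\frac1{1-s_r}\le\frac2{1-\eta(s_r)}\le2+\frac{2\eta(s_r)}{1-\Pi}.$$
Summing over $r$ gives
$$2k-1<B\le2k-(k-1)x+\frac{2(1-x)\Pi}{1-\Pi}.$$
Thus $2(1-x)\Pi/(1-\Pi)>(k-1)x-1>0$, so $\Pi>0$. Adding $2(1-x)$ to both sides of the first inequality gives the rest of (7).

Since $\Pi>0$, some $s_r$ exceeds $1/2$. Apply (5) to this size and (6) to the other $k-1$ sizes. Then use (7) and $2-A=A(k-2)$:
$$\begin{aligned}F&\ge\frac{A(1-x)}{x}-(1-A/2)(1-\Pi)-2\big((1-u)^+\big)^2\\&\ge\frac{(1-x)^2}{u^2\,(1+(k-3)x)}-2\big((1-u)^+\big)^2.\end{aligned}$$
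This is nonnegative if $u\ge1$.

If $u<1$, put $y=1-x\ge1-u^2$. Then $1+(k-3)x=2y+2u^2-1$. The function $y^2/(2y+2u^2-1)$ increases for $y>0$, and it equals $(1-u^2)^2$ at $y=1-u^2$. Therefore
$$F\ge(1-u)^2\Big(\frac{(1+u)^2}{u^2}-2\Big)\ge0.\qquad∎$$

### A.4 Proof of Proposition 1

Delete the items outside the support of $x$, and let $n'$ items remain. If $i\in N_r$ and $s_{ir}<1$, the capacity constraint gives
$$\sum_{j\in N_r\setminus\{i\}}x_j\,\phi_{s_{ir}}(s_{jr})\le\frac{1-x_is_{ir}}{1-s_{ir}}.\tag{8}$$

Suppose that some $x_i=1$. A resource with $s_{ir}=1$ then has no other user, and every other resource of $i$ contributes at most one by (8). Hence $a^i\cdot x\le k+1\le2k-1$.

We may now assume that $0<x_i<1$ for all $i$. Since $x$ is a vertex, at least $n'$ resource constraints are tight.

If $k=2$, each tight resource has at least two users, and there are at most $2n'$ item–resource incidences. So every resource in use has exactly two users, and $a^i\cdot x\le3$ for every $i$.

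Let $k\ge3$, and suppose that $a^i\cdot x>2k-1$ for every $i$. Pad the positive sizes of item $i$ with zeros to a list of length $k$. Let $B_i$ and $F_i$ be the quantities of Lemma 4 for this list and the value $x_i$. By (8), $B_i\ge a^i\cdot x>2k-1$, so $F_i\ge0$.

Apply Lemma 3 to each resource and remove its diagonal terms. This gives
$$\begin{aligned}\sum_ix_i\,(a^i\cdot x)&\le\sum_ix_i\Big(2k+x_i-\sum_r\big(\eta(s_{ir})+x_iq(s_{ir})\big)\Big)\\&=(2k-1)\sum_ix_i-\sum_ix_iF_i-A\Big(\sum_r\sum_is_{ir}x_i-n'\Big).\end{aligned}$$
The last bracket is nonnegative because at least $n'$ resources have load one. Hence the weighted average of $a^i\cdot x$ is at most $2k-1$, a contradiction. ∎

### A.5 Proof of Theorem 1

In each round, the required vertex is found by optimizing over the face of $\mathcal P$ on which items of nonpositive weight vanish. It is nonzero because singletons are feasible. Proposition 1 therefore supplies an item.

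Weights never increase, and each round sets a positive weight to zero. So there are $T\le n$ rounds. Each update multiplies a common denominator of the weights by at most a fixed common denominator of the charges. Encoding lengths thus remain polynomial.

Let $w^h$, $x^h$ and $i_h$ be the weights, vertex and item of round $h$, and let $\delta_h=w^h_{i_h}>0$. Let $S_h$ be the solution after $i_h$ is popped, with $S_{T+1}=\emptyset$. We prove by backward induction that
$$(2k-1)\,w^h(S_h)\ge\max_{x\in\mathcal P}w^h\cdot x.$$
For $h=T+1$, both sides are zero.

For $h\le T$, Lemma 2 gives $a^{i_h}(S_h)\ge1$. Also $w^{h+1}(S_h)=w^{h+1}(S_{h+1})$, since $w^{h+1}_{i_h}=0$. Hence
$$\begin{aligned}(2k-1)\,w^h(S_h)&\ge(2k-1)\,w^{h+1}(S_{h+1})+(2k-1)\,\delta_h\\&\ge w^{h+1}\cdot x^h+\delta_h\,a^{i_h}\cdot x^h=w^h\cdot x^h.\end{aligned}$$
The case $h=1$ is the claimed guarantee. Section 3.1 gives the matching lower bound. ∎

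## Appendix B: Proofs for Calibrated Exchange

### B.1 Proof of Lemma 5

*Sparse packing.* Sparsity is Lemma 1.

To define Swap, put $S_0=S\setminus(J\cup Q)$. For each resource $r$, find a minimum-price set $D_r\subseteq S_0$ such that $(S_0\setminus D_r)\cup Q$ respects $r$. Such a set exists because $Q$ is feasible. The knapsack dynamic program indexed by total price finds it in the required time. Return
$$S'=\Big(S_0\setminus\bigcup_rD_r\Big)\cup Q.$$

To define $Y$, take a circle of circumference one for each resource $r$. Represent the items of $S\cap N_r$ by disjoint half-open arcs whose lengths are their sizes. Do the same for $O\cap N_r$, and rotate this second layout uniformly at random.

For $i\ne j$, let $Y_{ij}$ count the resources in which the $O$-arc of $i$ meets the $S$-arc of $j$. Put $Y_{ii}=1$ for $i\in O\cap S$. Then $\mathbb EY_{ij}\le c_{ij}$.

Fix an outcome and $Q\subseteq O$. Deleting the items of $S_0$ whose arcs in $r$ meet an $O$-arc of $Q$ makes room for $Q$ in $r$. By the minimality of each $D_r$,
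$$\sum_r\lambda(D_r)\le\sum_{i\in Q}\sum_{j\in S_0}Y_{ij}\lambda_j.$$
Moreover,
$$\lambda(S')-\lambda(S)\ge\lambda(Q)-\lambda(J)-\lambda\big((Q\cap S)\setminus J\big)-\sum_r\lambda(D_r).$$
The diagonal entries of $Y$ account for the third term, and (2) follows.

*Multiple-interval graphs.* Let $c_{ij}=1$ if $i$ and $j$ intersect, including $i=j$, and let $c_{ij}=0$ otherwise. Define $\mathcal P\subseteq[0,1]^n$ by requiring $\sum_{j\ni v}x_j\le1$ for every right endpoint $v$.

Sparsity is the averaging argument of Bar-Yehuda et al. If two vertices intersect, one of them contains a right endpoint of the other. Therefore
$$\sum_{i,j\in U}c_{ij}x_ix_j\le2\sum_{i\in U}x_i\sum_{v\text{ right endpoint of }i}\ \sum_{j\ni v}x_j\le2t\,x(U).$$
Swap deletes the members of $S$ that intersect a member of $Q$, and then adds $Q$. Inequality (2) holds with $Y_{ij}=c_{ij}$. ∎

### B.2 Invariants and Running Time

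Only active items are inserted, and a move changes each $m_i$ by at most one. Hence, at all times,
$$L_0\le\psi_i\le L,\qquad(L-\psi_i)\,b_i\le m_i\le Lb_i,\qquad\frac{m_i}{M}\le\frac{x_i}{\rho}.\tag{9}$$
The potential is an integer between $0$ and $nHL^{p+1}$. For fixed $p$, the prices, the number of moves and the number of candidates per move are polynomial in $n$ and $\Delta$. So Algorithm 2 runs in polynomial time.

Inserting item $i$ raises $G$ by exactly $\lambda_i$. Removing item $j$ lowers $G$ by at most $\min\{L,\psi_j+1\}^p\le\lambda_j+pL^{p-1}$. At termination, every candidate replacement $S'$ of a final set $S$ therefore satisfies
$$\lambda(S')-\lambda(S)\le npL^{p-1}=\varepsilon L_0^p\le\varepsilon\min_j\lambda_j.\tag{10}$$

### B.3 Proof of Lemma 6

By linearity and down-closure, it suffices to treat the incidence vector of a feasible set $O$ of active items. Fix an outcome of the matrix $Y$ for $S$ and $O$.

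Every $i\in O$ has some $j\in S$ with $Y_{ij}\ge1$. Otherwise (2), with $Q=\{i\}$ and $J=\emptyset$, would contradict (10). Among these $j$, choose $j(i)$ of maximum price, and put
$$g_i=\lambda_i-\sum_{j\in S\setminus\{j(i)\}}Y_{ij}\lambda_j.$$
By the choice of $j(i)$,
$$\sum_{j\in S}Y_{ij}\frac{\lambda_j}{\lambda_i+\lambda_j}\ge\frac{\sum_{j\in S}Y_{ij}\lambda_j}{\lambda_i+\lambda_{j(i)}}\ge1-\frac{g_i}{\lambda_i+\lambda_{j(i)}}.$$
It follows that
$$T_i:=\psi_i\Big(1-\varepsilon-\sum_{j\in S}Y_{ij}\frac{\lambda_j}{\lambda_i+\lambda_j}\Big)\le\psi_i\Big(\frac{g_i}{\lambda_i+\lambda_{j(i)}}-\varepsilon\Big).$$
In particular, $T_i\le0$ whenever $g_i\le\varepsilon\lambda_{j(i)}$.

For $j\in S$, let $Q_j=\{i\in O:j(i)=j,\ g_i>\varepsilon\lambda_j\}$. By (2) and (10) with $J=\{j\}$, every $Q\subseteq Q_j$ with $|Q|\le p+1$ satisfies
$$\sum_{i\in Q}g_i\le(1+\varepsilon)\lambda_j.$$
A subset of size $p+1$ would violate this bound. Hence $|Q_j|\le p$, and the bound holds for $Q_j$ itself.

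Next, $\psi_i/(\lambda_i+\lambda_j)\le\psi_j/\lambda_j$ for all $i,j$. This is clear if $\psi_i\le\psi_j$. Otherwise it follows from $\psi_i^{1-p}\le\psi_j^{1-p}$. Therefore
$$\sum_{i\in O}T_i\le\sum_{j\in S}\frac{\psi_j}{\lambda_j}\sum_{i\in Q_j}g_i\le(1+\varepsilon)\,\psi(S).$$
Taking expectations and using $\mathbb EY_{ij}\le c_{ij}$ proves (3). ∎

### B.4 Proof of Lemma 7

Let $V=\sum_ix_i\psi_i$. Inactive items contribute at most $nL_0$ to $V$. Averaging (3) over the $M$ sets and using (9) gives
$$(1-\varepsilon)(V-nL_0)\le\frac1\rho\Big[(1+\varepsilon)V+\sum_{i,j}c_{ij}x_ix_j\frac{\psi_i\lambda_j}{\lambda_i+\lambda_j}\Big].\tag{11}$$

If $\psi_j=u\psi_i$ with $u\ge1$, then $u^p\ge p(u-1)$. Hence
$$\frac{\psi_i\lambda_j+\psi_j\lambda_i}{\lambda_i+\lambda_j}=\psi_i\Big(1+\frac{u-1}{1+u^p}\Big)\le(1+\varepsilon)\min\{\psi_i,\psi_j\}.$$
Applying sparsity to the sets $U_\theta=\{i:\psi_i\ge\theta\}$ gives
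$$\sum_{i,j}c_{ij}x_ix_j\min\{\psi_i,\psi_j\}=\sum_{\theta=1}^L\ \sum_{i,j\in U_\theta}c_{ij}x_ix_j\le\Delta V.$$
Since $c$ is symmetric, the double sum in (11) is at most $(1+\varepsilon)\Delta V/2$.

By the choice of $\rho$, the right side of (11) is then at most $(1-2\varepsilon)V$. Rearranging gives $V\le nL_0/\varepsilon=\varepsilon L$.

Finally, write $w_{\max}=\max_iw_i$. By (9) and $b_i\ge Hx_i-1$,
$$\begin{aligned}\sum_\ell w(S_\ell)=\sum_iw_im_i&\ge\sum_iw_i(L-\psi_i)(Hx_i-1)\\&\ge LH\,w\cdot x-HVw_{\max}-nLw_{\max}\\&\ge LH\,(w\cdot x-2\varepsilon w_{\max}).\qquad∎\end{aligned}$$

### B.5 Proof of Proposition 2

We use the central-cut ellipsoid method in the following form (Grötschel et al., 1988, Section 3.2). Let $\mathcal K\subseteq[0,1]^n$ be closed and convex, and let $v\in(0,1)$. Suppose that, at each rational query point, a routine either stops or returns an inequality valid for $\mathcal K$ and violated by the point. Then the method either reaches a stop or certifies that $\operatorname{vol}(\mathcal K)\le v$. The number and encoding lengths of its queries are polynomial in $n$ and $\log(1/v)$.

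We have $w_{\max}\le\mathrm{OPT}\le nw_{\max}$. Try every target
$$\tau=(1-\varepsilon)(1+\varepsilon)^hw_{\max},\qquad h=0,1,\dots,\lfloor\log_{1+\varepsilon}n\rfloor.$$
One of them satisfies $(1-2\varepsilon)\,\mathrm{OPT}\le\tau\le(1-\varepsilon)\,\mathrm{OPT}$.

For each target, let $\mathcal K$ be the convex hull of the incidence vectors of $\mathcal F$, intersected with $\{z:w\cdot z\ge\tau\}$. Take $v=\varepsilon^n/(2\,n!)$, and answer a query $x$ as follows.

1. If $x\notin\mathcal P$ or $w\cdot x<\tau$, return a violated constraint.
2. Otherwise run Algorithm 2. If $x$ violates (3) for some final set, return that inequality. It is valid by Lemma 6.
3. Otherwise stop and record the heaviest final set.

Consider the correct target. The set $\mathcal K$ then contains
$$(1-\varepsilon)\mathbf 1_O+\varepsilon\operatorname{conv}\{0,e_1,\dots,e_n\},$$
where $O$ is an optimal solution and the $e_i$ are the unit vectors. This simplex has volume $\varepsilon^n/n!>v$, so the method reaches a stop.

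By Lemma 7 and $M\le(1+\varepsilon)\rho LH$, the recorded set has weight at least
$$\frac{(1-4\varepsilon)\,\mathrm{OPT}}{(1+\varepsilon)\rho}=\frac{(1-4\varepsilon)(1-2\varepsilon)}{(1+\varepsilon)^2}\cdot\frac{\mathrm{OPT}}{1+\Delta/2}.$$
Choose $p=1/\varepsilon$ so large that the first factor is at least $1/(1+\varepsilon')$, and return the best set recorded over all targets. ∎
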